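# Submodular valuations are polynomially far from substitutes, and within Õ(m^{1/3}) of coverage

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that some submodular valuations on $m$ items cannot be approximated pointwise within a factor better than $\tilde\Omega(m^{1/7})$ by a gross substitutes valuation. We also prove a lower bound of $\tilde\Omega(m^{1/9})$ for sums of such valuations, which include all matroid rank sums. The best previous lower bounds were $\Omega(\log m/\log\log m)$ for gross substitutes and a constant for matroid rank sums. The proof uses a hidden random bisection, resembling that of Dughmi and Vondrák, as a structural obstacle rather than an obstacle for algorithms. We also improve the upper bounds from $\tilde O(\sqrt m)$ to $\tilde O(m^{1/3})$. This closes the gap between $m^{1/3}$ and $m^{1/2}$ for sketching submodular functions, for approximating them by coverage functions, and for learning them from polynomially many samples.

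## 1. Introduction

A *valuation* is a monotone set function on $m$ items with $f(\emptyset)=0$. A function $g$ *approximates $f$ within $\rho$* if
$$g(S)\le f(S)\le \rho\, g(S)\qquad\text{for every set }S.$$
We ask how well submodular valuations can be approximated by the following subclasses.

- **GS:** gross substitutes valuations. These include matroid rank functions and **OXS** valuations, in which $g(S)$ is the maximum weight of a matching of $S$ into a fixed set of slots [LLN].
- **MRS:** nonnegative combinations of matroid rank functions. These include **coverage** functions, in which $g(S)$ is the weight of a union of sets indexed by $S$.
- **ΣGS:** finite sums of GS valuations. This class contains all of the above.

### Previous results

Dobzinski, Feige, Feldman and Paes Leme [DFFP] proved that the worst-case ratio for GS lies between $\Omega(\log m/\log\log m)$ and $\tilde O(\sqrt m)$. They named its determination as their main open problem, and left open whether their lower bound is tight. They also asked how well GS approximates coverage functions, for which they had the same lower bound.

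Devanur, Dughmi, Schwartz, Sharma and Singh [DDSSS] asked how well MRS approximates submodular valuations, and [DFFP] repeated the question. The known bounds were a constant greater than 1 and $\tilde O(\sqrt m)$. For approximation by coverage functions, [DDSSS] give $\Omega(m^{1/3}/\log^2m)$ and $O(\sqrt m\log m)$.

A *sketch* is an approximating function with a polynomial-size description. Goemans, Harvey, Iwata and Mirrokni [GHIM] gave sketches with ratio $\tilde O(\sqrt m)$; see also [BDFKNR, CD]. Balcan and Harvey [BH] proved a lower bound of $\tilde\Omega(m^{1/3})$. For learning from polynomially many samples in their PMAC model, they proved the bounds $\tilde\Omega(m^{1/3})$ and $O(\sqrt m)$.

### New results

**Theorem 1.** For every sufficiently large $m$, the following valuations on $m$ items exist.

1. A submodular valuation for which every ΣGS approximation, and hence every MRS approximation, has ratio $\Omega(m^{1/9}/\log^{4/9}m)$.
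2. A submodular valuation for which every GS approximation has ratio $\Omega((m/\log m)^{1/7})$.
3. A coverage valuation for which every GS approximation has ratio $\Omega(m^{1/4000})$.

**Theorem 2.** Let $f$ be a submodular valuation on $m\ge2$ items.

1. Some function $\sigma$ approximates $f$ within $\rho_m=O((m\log m)^{1/3})$ and is described by $O(m\log^2m)$ bits together with the singleton values of $f$, rounded to powers of two.
2. Some coverage valuation, and also some OXS valuation, approximates $f$ within $O(m^{1/3}\log^{7/3}m)$.
3. Suppose a learner receives $O\big(\varepsilon^{-1}(m\log^2m\,\log(2/\varepsilon)+\log(1/\delta))\big)$ independent samples $(S,f(S))$, with $S$ drawn from an arbitrary unknown distribution. With probability at least $1-\delta$, it can output $\sigma$ such that $\Pr_S[\sigma(S)\le f(S)\le\rho_m\sigma(S)]\ge1-\varepsilon$.

Thus the ratios in the three questions above about GS and MRS are all polynomial in $m$. Their exact exponents remain open. For sketching, approximation by coverage functions, and learning from polynomially many samples, the exponent is exactly $1/3$.

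Theorem 2 makes no claim about running time. In particular, the sketch cannot be found with polynomially many value queries, by the $\tilde\Omega(\sqrt m)$ lower bound of [GHIM].

### The idea

Dughmi and Vondrák [DV] showed that the truthful mechanism for matroid rank sums of [DRY] cannot be extended to all submodular valuations. Building on the symmetry gap technique [V], they hide a random bisection inside a submodular function. The function looks symmetric to an algorithm making few queries, but its values depend on the bisection.

Our construction resembles theirs, but a pointwise approximation may depend on the entire function, and the hiding takes another form. We build one function that contains *every* bisection of a block of items. It is exactly symmetric on the block. After the *key* of a bisection is bought, items on one side have marginal value $1/k$ and items on the other side have marginal value $1$.

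Section 2 shows that sums of GS valuations cannot hide bisections in this way. Section 3 shows that submodular functions can. It also shares the cost of each key among many blocks, using the expansion and truncation technique of [BH], which turns a gap in marginal values into a gap in values. Section 4 deduces Theorem 1. Section 5 proves Theorem 2 by a separate argument.

**Notation.** We write $[n]=\{1,\dots,n\}$, with $[0]=\emptyset$, and $g(x\mid S)=g(S+x)-g(S)$. For a submodular valuation,
$$g(S)\le g(Z)+\sum_{x\in S}g(x\mid Z).\tag{1}$$

## 2. Substitutes cannot hide a bisection

We use two standard facts. GS valuations are submodular [GuS]. They also satisfy the following exchange property [FY]. For all sets $X,Y$ and all $x\in X\setminus Y$, either
$$g(X)+g(Y)\le g(X-x)+g(Y+x),$$
or some $y\in Y\setminus X$ satisfies
$$g(X)+g(Y)\le g(X-x+y)+g(Y+x-y).$$

**Lemma 3.** Let $g$ be a GS valuation and $t\ge0$. If $g(y\mid Z)\le t$ for all $y\in D$, then $g(x\mid Z)\le g(x\mid D)+t$ for every item $x$.

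*Proof.* This is immediate if $x\in Z\cup D$. Otherwise apply the exchange property to $X=Z+x$ and $Y=Z\cup D$. The first alternative gives $g(x\mid Z)\le g(x\mid Y)$. The second, with monotonicity, gives $g(x\mid Z)\le g(y\mid Z)+g(x\mid Y)$ for some $y\in D$. Finally, $g(x\mid Y)\le g(x\mid D)$. ∎

Submodularity alone would give the error term $t|D|$ in place of $t$.

**Lemma 4.** Let $g\in\Sigma\mathrm{GS}$, let $Q$ be a set of $n\ge2$ items, and let $A$ be a uniformly random subset of $Q$. Let $Z_A$ be any set of items depending on $A$, not necessarily contained in $Q$. Then
$$\mathbb E\sum_{x\in Q\setminus A}g(x\mid Z_A)\ \le\ 4\,\mathbb E\sum_{x\in A}g(x\mid Z_A)+8\,g(Q)\ln^2(n+1).$$

*Proof.* The inequality is linear in $g$, so we may assume that $g$ is GS. We may also assume $g(Q)>0$. We use a greedy compression argument, similar to the one in [GHRU].

For $t>0$ and $D\subseteq Q$, let $H_t(D)=\{x\in Q: g(x\mid D)>t\}$. Define
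$$\mathcal H_t=\{H_t(D): D\subseteq Q,\ |D|\le g(Q)/t\}.$$
This family does not depend on $A$, and $|\mathcal H_t|\le(n+1)^{g(Q)/t}$.

Fix any set $Z$, and let $C=\{x\in Q:g(x\mid Z)\le t\}$. Starting from $D=\emptyset$, repeatedly add an item $x\in C$ with $g(x\mid D)>t$, until there is none. Then $t|D|\le g(D)\le g(Q)$, so $H=H_t(D)$ belongs to $\mathcal H_t$. Moreover,
$$\{x\in Q:g(x\mid Z)>2t\}\ \subseteq\ H\ \subseteq\ \{x\in Q:g(x\mid Z)>t\}.$$
The first inclusion is Lemma 3. The second holds because $H\cap C=\emptyset$.

Put $\Delta_t(A)=\max_{H\in\mathcal H_t}\big(|H\setminus A|-2|H\cap A|\big)$. The inclusions give, for all $A$ and $Z$,
$$\#\{x\in Q\setminus A:g(x\mid Z)>2t\}-2\,\#\{x\in A:g(x\mid Z)>t\}\le\Delta_t(A).$$
Integrating over $t>0$ yields
$$\tfrac12\sum_{x\in Q\setminus A}g(x\mid Z)-2\sum_{x\in A}g(x\mid Z)\le\int_0^\infty\Delta_t(A)\,dt.\tag{2}$$

For each fixed $H$,
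$$\mathbb E\,(3/2)^{|H\setminus A|-2|H\cap A|}=(35/36)^{|H|}\le1.$$
Hence $\mathbb E\,(3/2)^{\Delta_t(A)}\le|\mathcal H_t|$, and Jensen's inequality gives
$$\mathbb E\,\Delta_t(A)\le\log_{3/2}|\mathcal H_t|\le \frac{3g(Q)\ln(n+1)}{t}.$$
Also $\Delta_t\le n$ always, and $\Delta_t=0$ for $t\ge g(Q)$. Splitting the integral at $g(Q)/n$, we obtain
$$\int_0^\infty\mathbb E\,\Delta_t(A)\,dt\le g(Q)\big(1+3\ln(n+1)\ln n\big)\le4g(Q)\ln^2(n+1).$$
Set $Z=Z_A$ in (2), take expectations, and multiply by 2. ∎

The next lemma supplies the sets $Z$ to which we will apply Lemmas 3 and 4.

**Lemma 5.** Let $g$ be a valuation and $\varepsilon>0$. Suppose $g(S)\le R+\varepsilon|S|$ for all $S\subseteq W$. Then some $Z\subseteq W$ satisfies $g(Z)\le2R$ and $g(x\mid Z)\le2\varepsilon$ for all $x\in W$.

*Proof.* Starting from the empty set, add items of $W$ with marginal value greater than $2\varepsilon$, until there is none. The resulting set satisfies $2\varepsilon|Z|\le g(Z)\le R+\varepsilon|Z|$. So $\varepsilon|Z|\le R$ and $g(Z)\le2R$. ∎

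## 3. Submodular functions can hide every bisection

### One block

Fix an integer $k\ge2$. Let $Q$ be a set of items and $K$ a set of keys. Each key $c$ has an arbitrary associated subset $A_c\subseteq Q$. For $J\subseteq K$ and $S\subseteq Q$, define
$$\beta_c(S)=\min\Big\{1,\ \frac{|S\cap A_c|}{k}+|S\setminus A_c|\Big\},\qquad
\Phi(J,S)=\begin{cases}\min\{|S|,k\}&J=\emptyset,\\ k+\beta_c(S)&J=\{c\},\\ k+1&|J|\ge2.\end{cases}$$

**Lemma 6.** The function $\Phi$ is submodular on $K\sqcup Q$ and nondecreasing in $S$.

*Proof.* Monotonicity in $S$ is clear. For submodularity, it suffices to check that adding one new element $y$ never increases the marginal value of another new element $x$. This condition is symmetric in $x$ and $y$, so there are two cases.

Suppose $x$ is an item. In the three cases of the definition, its marginal value is respectively
$$\mathbf 1[|S|<k],\qquad \beta_c(x\mid S),\qquad 0.$$
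Each is nonincreasing in $S$. Each is also at least the next, because $0\le\beta_c(x\mid S)\le1$, and because $\beta_c(S)=1$ when $|S|\ge k$.

Suppose $x$ and $y$ are both keys. When $J=\emptyset$, the marginal value of $x$ is $k+\beta_x(S)-\min\{|S|,k\}\ge1$. When $|J|=1$ it lies in $[0,1]$, and when $|J|\ge2$ it is $0$. ∎

### Many blocks

**Proposition 7.** Let $k,n\ge2$ be integers, and let $\mathcal A$ be a nonempty family of subsets of $[n]$. Put
$$N=44k^3,\qquad\lambda=\lceil\log_2(N|\mathcal A|)\rceil,\qquad P=k^2\lambda,\qquad\mathcal B=[P]\times[N].$$
There is a submodular valuation $f$ on the $44k^5\lambda n$ items $\mathcal B\times[n]$, and for each $A\in\mathcal A$ a partition $\mathcal P_A$ of $\mathcal B$ into sets of size $P$, such that:

- **(a)** $f(\{b\}\times[n])\le k$ for every $b\in\mathcal B$;
- **(b)** $f(S)\le(2P+|S|)/k$ whenever $L\in\mathcal P_A$ and $S\subseteq L\times A$;
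- **(c)** $f(L\times\{i\})=P$ whenever $L\in\mathcal P_A$ and $i\in[n]\setminus A$.

*Proof.* **The partitions.** Let the set of keys be $K=\mathcal A\times[N]$, so $|K|\le2^\lambda$. For each $A\in\mathcal A$ and $p\in[P]$, choose an independent uniformly random permutation $\pi_{A,p}$ of $[N]$. For a key $c=(A,\nu)$, put
$$L_c=\{(p,\pi_{A,p}(\nu)):p\in[P]\}.$$
For fixed $A$, these $N$ sets form the partition $\mathcal P_A$. For $J\subseteq K$, write
$$\Gamma(J)=\bigcup_{c\in J}L_c,\qquad \operatorname{ov}(J)=P|J|-|\Gamma(J)|.$$
We claim that the permutations can be chosen so that
$$\operatorname{ov}(J)\le\lambda|J|\qquad\text{whenever }|J|\le2k.\tag{3}$$

Fix $J$ of size $s$, where $1\le s\le2k$. Reveal the $sP$ elements of the sets $L_c$, $c\in J$, one at a time. Then $\operatorname{ov}(J)$ is the number of repeats. Given the past, each element is uniform among at least $N-s\ge N/2$ possibilities, of which at most $2k$ are repeats. Hence
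$$\Pr[\operatorname{ov}(J)\ge\lambda s]\le\binom{sP}{\lambda s}\Big(\frac{4k}{N}\Big)^{\lambda s}\le\Big(\frac{4ek^3}{N}\Big)^{\lambda s}\le4^{-\lambda s}.$$
There are at most $2^{\lambda s}$ such sets $J$, and $\sum_{s\ge1}2^{-\lambda s}<1$. So we can fix permutations satisfying (3).

**The valuation.** For $b\in\mathcal B$, let $\Phi_b$ be the function of Lemma 6 with items $Q_b=\{b\}\times[n]$ and keys $K_b=\{c:b\in L_c\}$. The subset associated with the key $(A,\nu)$ is $\{b\}\times A$. Define
$$F(J,S)=\sum_{b\in\mathcal B}\Phi_b(J\cap K_b,\,S\cap Q_b)-(kP-2k\lambda)|J|.$$
This function is jointly submodular in $(J,S)$ and nondecreasing in $S$. Each term with $b\in\Gamma(J)$ is at least $k$, and the other terms are nonnegative. Thus, for $|J|\le2k$,
$$F(J,S)\ \ge\ k|\Gamma(J)|-(kP-2k\lambda)|J|\ =\ 2k\lambda|J|-k\operatorname{ov}(J)\ \ge\ k\lambda|J|.\tag{4}$$
Now eliminate the keys by setting
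$$f(S)=\min\Big\{P,\ \min_{|J|\le k}F(J,S)\Big\}.$$
This function is monotone, and $f(\emptyset)=0$ by (4). If $k<|J|\le2k$, then (4) gives $F(J,S)\ge P$. Therefore $f(S)\le F(J,S)$ for every $J$ with $|J|\le2k$.

To prove submodularity, take sets $S,T$. If $f(S)=P$ or $f(T)=P$, the submodular inequality follows from monotonicity and $f\le P$. Otherwise $f(S)=F(J,S)$ and $f(T)=F(J',T)$ with $|J|,|J'|\le k$. Then
$$f(S)+f(T)\ge F(J\cup J',S\cup T)+F(J\cap J',S\cap T)\ge f(S\cup T)+f(S\cap T).$$

**The three properties.** For (a), take $J=\emptyset$. For (b) and (c), write $L=L_c$ with $c=(A,\nu)$. If $S\subseteq L\times A$, then
$$f(S)\le F(\{c\},S)\le2k\lambda+|S|/k=(2P+|S|)/k,$$
which is (b).

For (c), let $I=L\times\{i\}$ with $i\notin A$. Clearly $F(\emptyset,I)=P$. Suppose $1\le|J|\le k$. A block $b\in L\setminus\Gamma(J\setminus\{c\})$ contributes $k+1$ to $F(J,I)$ if $c\in J$, and contributes $1$ otherwise. In both cases this is one more than the amount counted for that block in (4). By (3),
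$$|L\cap\Gamma(J\setminus\{c\})|\le\operatorname{ov}(J\cup\{c\})\le\lambda(|J|+1)\le k\lambda|J|.$$
So there are at least $P-k\lambda|J|$ such blocks. Adding this to (4) gives $F(J,I)\ge P$, and hence $f(I)=P$. ∎

## 4. Proof of Theorem 1

Each construction below has an integer parameter. For a given $m$, take the largest parameter for which the instance has at most $m$ items, and pad it with items of value zero. This is valid because a restriction of a GS valuation is GS.

### Part 1: sums of GS valuations

Apply Proposition 7 with $n=\lceil k^2\ln^2k\rceil$ and $\mathcal A=2^{[n]}$. Then $\lambda=O(n)$, so there are $O(k^9\log^4k)$ items.

Suppose $g\in\Sigma\mathrm{GS}$ and $g\le f\le\rho g$. For each $A\subseteq[n]$ and $L\in\mathcal P_A$, property (b) and Lemma 5 give a set $Z_{A,L}$ with
$$g(Z_{A,L})\le4P/k,\qquad g(x\mid Z_{A,L})\le2/k\quad\text{for all }x\in L\times A.\tag{5}$$
For $i\notin A$, property (c) and (1) give
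$$\frac P\rho\le g(L\times\{i\})\le\frac{4P}k+\sum_{b\in L}g\big((b,i)\mid Z_{A,L}\big).\tag{6}$$

Write $Z_{A,b}=Z_{A,L}$, where $L$ is the part of $\mathcal P_A$ containing $b$. Choose $A\subseteq[n]$ and $b\in\mathcal B$ independently and uniformly. Sum (6) over $L\in\mathcal P_A$ and $i\notin A$, divide by $|\mathcal B|$, and average over $A$. This gives
$$\frac n2\Big(\frac1\rho-\frac4k\Big)\le\mathbb E\sum_{i\notin A}g\big((b,i)\mid Z_{A,b}\big).$$
For each fixed $b$, apply Lemma 4 to $Q=\{b\}\times[n]$. By (5) and property (a), the right side is at most
$$4\cdot\frac n2\cdot\frac2k+8k\ln^2(n+1).$$
Therefore
$$\frac1\rho\le\frac{12}k+\frac{16k\ln^2(n+1)}n=O(1/k).$$
So $\rho=\Omega(k)=\Omega(m^{1/9}/\log^{4/9}m)$. ∎

### Part 2: a single GS valuation

Against a single GS valuation, it is enough to hide a chain of subsets.

**Lemma 8.** Let $f$ be a valuation on $\mathcal B\times[n]$, and let $\varepsilon>0$. For each $i\in[n]$, let $\mathcal P_i$ be a partition of $\mathcal B$ into sets of size $P$. Suppose that:

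- **(a′)** $f(\{b\}\times[n])\le\varepsilon n$ for every $b\in\mathcal B$;
- **(b′)** $f(S)\le\varepsilon(2P+|S|)$ whenever $L\in\mathcal P_i$ and $S\subseteq L\times[i-1]$;
- **(c′)** $f(L\times\{i\})\ge P$ whenever $L\in\mathcal P_i$.

Then every GS approximation of $f$ has ratio at least $1/(7\varepsilon)$.

*Proof.* Let $g$ be GS with $g\le f\le\rho g$. Fix $i$ and $L\in\mathcal P_i$. Lemma 5 gives a set $Z$ with $g(Z)\le4\varepsilon P$ and $g(x\mid Z)\le2\varepsilon$ on $L\times[i-1]$. Apply (1), and then Lemma 3 with $D=\{b\}\times[i-1]$ for each $b\in L$:
$$\frac P\rho\le g(L\times\{i\})\le6\varepsilon P+\sum_{b\in L}g\big((b,i)\mid\{b\}\times[i-1]\big).$$
Sum over $i$ and $L\in\mathcal P_i$. For each $b$, the marginal values telescope to $g(\{b\}\times[n])\le\varepsilon n$. Hence $n|\mathcal B|/\rho\le7\varepsilon n|\mathcal B|$. ∎

Apply Proposition 7 with $n=k^2$ and $\mathcal A=\{[i-1]:i\in[n]\}$. Then $\lambda=O(\log k)$, so there are $O(k^7\log k)$ items. Lemma 8 applies with $\varepsilon=1/k$, and gives $\rho\ge k/7=\Omega((m/\log m)^{1/7})$. ∎

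### Part 3: a coverage function

Here a constant gain is compounded $\Theta(\log m)$ times, in the spirit of the gap amplification in [DV].

Let $r$ be a positive even integer, and put $n=3^r$, $d=36r$ and $q=2^9$. A word in $[36]^r$ agrees in at least $r/2$ positions with at most $2^r36^{r/2}=12^r$ words. We can therefore greedily choose $3^r$ words, any two of which agree in fewer than $r/2$ positions. Viewing each word as a set of (position, letter) pairs gives sets $C_1,\dots,C_n\subseteq[d]$ with
$$|C_i|=r,\qquad|C_i\setminus C_{j}|\ge r/2\quad(i\ne j).$$

Let $\mathcal B=[q]^d$, and let $T$ be a uniformly random subset of $[d]$. On the items $\mathcal B\times[n]$, define
$$f(S)=2^r\,\mathbb E_T\,\big|\{\,b|_T:\ (b,i)\in S\text{ for some }i\text{ with }C_i\subseteq T\,\}\big|.$$
This is a coverage function. Its universe consists of the pairs $(T,y)$ with $y\in[q]^T$, each of weight $2^{r-d}$.

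Put two vectors in the same part of $\mathcal P_i$ when they agree outside $C_i$. The parts have size $P=q^r$. We check the hypotheses of Lemma 8 with $\varepsilon=e^{-r/16}$.

For (a′), we have $f(\{b\}\times[n])\le2^r\le\varepsilon3^r$. For (c′), we have $f(L\times\{i\})=2^r\Pr[C_i\subseteq T]\,q^r=P$.

For (b′), let $L\in\mathcal P_i$ and $S\subseteq L\times[i-1]$. If $|C_i\setminus T|\ge r/8$, the vectors in $L$ have at most $q^{7r/8}$ distinct restrictions to $T$. Such sets $T$ contribute at most $2^rq^{7r/8}=2^{-r/8}P\le\varepsilon P$ to $f(S)$. Through the remaining sets $T$, each item $(b,j)\in S$ contributes at most
$$\Pr\big[\,|C_i\setminus T|<r/8\ \big|\ C_{j}\subseteq T\,\big]\le\Pr[\mathrm{Bin}(r/2,1/2)<r/8]\le e^{-r/16},$$
by Hoeffding's inequality. Thus $f(S)\le\varepsilon(P+|S|)$.

Lemma 8 gives $\rho\ge e^{r/16}/7$. There are $2^{324r}3^r\le2^{326r}$ items, so $\rho=\Omega(m^{1/4000})$. ∎

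## 5. Proof of Theorem 2

Items with $f(\{x\})=0$ do not affect $f$, so we discard them. Put
$$\ell=\lceil\log_2m\rceil,\qquad a=\big(2m(2\ell+1)\big)^{1/3},\qquad\rho_m=4a+2.$$
A maximum over an empty set is $0$.

We split the items into cheap parts and record their expected marginal values with respect to a random union of parts. Expected marginal values with respect to a random set are a standard tool [CCPV]. Here we sample whole parts, with probabilities inversely proportional to their value per item.

### One scale

**Lemma 9.** Let $u>0$, and let $E$ be a set of items with $f(\{x\})\le u$ for all $x\in E$. There are sets $U_0\subseteq\dots\subseteq U_\ell\subseteq E$, a partition $(B_v)$ of $E$, and weights $z_x\in\{0,u/m,2u/m,\dots,u\}$ with the following properties. Define
$$r_i(S)=u\min\{1,\,2^{-i}|S\cap U_i|\},\qquad h(S)=\sum_v\max_{x\in S\cap B_v}z_x.$$
Then, for every $S\subseteq E$:

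1. each of $r_0(S),\dots,r_\ell(S),h(S)$ is at most $f(S)$;
2. if all these numbers are less than $u$, then $f(S)\le2au$.

*Proof.* **The partition.** Choose $B_1,B_2,\dots$ in order. Among the nonempty sets $B$ of remaining items with $f(B)\le u$, let $B_v$ minimize $f(B)/|B|$. Such a set exists because singletons qualify. Write $\tau_v=f(B_v)/|B_v|$. Then $0<\tau_1\le\tau_2\le\cdots$.

Let $U_i$ be the union of the parts with $\tau_v\ge2^{-i}u$. A nonempty set $T\subseteq U_i$ was available when the first of these parts was chosen. So either $f(T)>u$ or $f(T)\ge2^{-i}u|T|$. This proves $r_i\le f$.

**The weights.** Let $X$ be a random union of parts, containing $B_v$ independently with probability
$$p_v=\min\Big\{1,\frac{au}{m\tau_v}\Big\}.$$
By subadditivity,
$$\mathbb E f(X)\le\sum_vp_v\tau_v|B_v|\le au.\tag{7}$$
For $x\in B_v$, put $w_x=\mathbb Ef(x\mid X)$. Let $z_x$ be $p_vw_x$ rounded down to a multiple of $u/m$.

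Fix $S\subseteq E$, and write
$$s_v=|S\cap B_v|,\qquad\mu_v=\max_{x\in S\cap B_v}w_x,\qquad h^*=\sum_vp_v\mu_v.$$
Then $h(S)\le h^*\le h(S)+u$.

For each part that meets $S$, choose $x_v\in S\cap B_v$ attaining $\mu_v$. Add the items $x_v$ that lie in $X$ one at a time. The items added before $x_v$ lie in $X\setminus B_v$, so
$$f(S)\ge\sum_{v:s_v>0}\mathbf 1[B_v\subseteq X]\,f(x_v\mid X\setminus B_v).$$
The two factors in each term are independent, and $\mathbb Ef(x_v\mid X\setminus B_v)\ge\mu_v$. Taking expectations gives $f(S)\ge h^*\ge h(S)$. This completes the first assertion.

**The second assertion.** Suppose $h(S)<u$ and $r_i(S)<u$ for all $i$. Then $h^*\le2u$, and $|S\cap U_i|<2^i$ for all $i$. In particular $S\cap U_0=\emptyset$.

Consider the sum $\sum_vs_v\tau_v$. For $1\le i\le\ell$, the items of $S$ in $U_i\setminus U_{i-1}$ contribute at most $2^i\cdot2^{1-i}u=2u$. The items outside $U_\ell$ contribute at most $m2^{-\ell}u\le u$. Hence
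$$\sum_{v:p_v<1}\frac{s_v}{p_v}\le\frac m{au}\sum_vs_v\tau_v\le\frac{m(2\ell+1)}a.\tag{8}$$

The expected marginal value of the set $S\cap B_v$ with respect to $X$ is zero if $p_v=1$. In all cases it is at most $f(B_v)\le u$ and at most $s_v\mu_v$, and so at most $\sqrt{us_v\mu_v}$. By submodularity, (7), the Cauchy–Schwarz inequality and (8),
$$\begin{aligned}f(S)&\le au+\sum_{v:p_v<1}\sqrt{us_v\mu_v}\\&\le au+\Big(u\,h^*\sum_{v:p_v<1}\frac{s_v}{p_v}\Big)^{1/2}\\&\le au+u\sqrt{\frac{2m(2\ell+1)}a}\ =\ 2au.\qquad∎\end{aligned}$$

### Part 1: the sketch

We combine scales using overlapping ranges of singleton values, as in [BDFKNR, CD].

Let $\bar f(x)$ be $f(\{x\})$ rounded up to an integer power of two. For each integer power of two $u$, let
$$E_u=\{x:2^{-\ell}u<\bar f(x)\le u\}.$$
Each item lies in exactly $\ell$ of these sets. Apply Lemma 9 to each nonempty $E_u$, and evaluate the resulting functions on $S\cap E_u$. Call these functions *pieces*. Add one more piece, $S\mapsto\max_{x\in S}\bar f(x)/2$. Let $\sigma$ be the maximum of all the pieces. Then $\sigma\le f$.

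For nonempty $S$, let $u$ be the least power of two strictly greater than $\sigma(S)$, so $u\le2\sigma(S)$. The extra piece ensures that $\bar f(x)\le u$ for all $x\in S$. Hence $f(S\setminus E_u)\le m2^{-\ell}u\le u$. Lemma 9 gives $f(S\cap E_u)\le2au$. Therefore
$$f(S)\le(2a+1)u\le\rho_m\sigma(S).$$

To describe $\sigma$, store the values $\bar f(x)$. For each of the at most $m\ell$ pairs $(x,u)$ with $x\in E_u$, also store the index of the part containing $x$, the first $i$ with $x\in U_i$ (if any), and the integer $mz_x/u$. This takes $O(\log m)$ bits per pair. ∎

### Part 2: OXS and coverage valuations

We first bound the sum of the pieces. Fix a nonempty set $S$, and let $y=\max_{x\in S}\bar f(x)\le2f(S)$.

- For $u\ge2^\ell y$, the set $S\cap E_u$ is empty.
- For each of the $2\ell-1$ scales with $2^{-\ell}y<u<2^\ell y$, we have $f(S\cap E_u)\le f(S)$.
- For $u\le2^{-\ell}y$, we have $f(S\cap E_u)\le mu$. These bounds sum to at most $2y\le4f(S)$.

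Each scale has $\ell+2$ pieces. So the sum of all pieces is at most $\kappa f$, where $\kappa=1+(\ell+2)(2\ell+3)=O(\log^2m)$.

Every piece is OXS: $r_i$ has $2^i$ identical slots, $h$ has one slot per part, and the extra piece has one slot. Let $g$ be the OXS valuation that uses the disjoint union of all these slots. It lies between the maximum and the sum of the pieces. Hence $g/\kappa$ approximates $f$ within $\kappa\rho_m=O(m^{1/3}\log^{7/3}m)$.

For coverage, the identity
$$\max_{x\in S}z_x=\int_0^\infty\mathbf 1[\text{some }x\in S\text{ has }z_x>t]\,dt$$
shows that $h$ and the extra piece are coverage functions. Replace each $r_i$ by
$$u\big(1-(1-2^{-i})^{|S\cap U_i|}\big).$$
This standard replacement (compare [DDSSS]) lies between $(1-1/e)r_i$ and $r_i$. It is a coverage function, being $u$ times the probability that $S$ meets a random subset of $U_i$. The sum of the resulting pieces, divided by $\kappa$, is a coverage function that approximates $f$ within $\kappa\rho_m/(1-1/e)$. ∎

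### Part 3: learning

Let $\mathcal C$ be the class of all functions $\sigma$ that Part 1 can produce on $m$ items. Each has the form
$$\sigma(S)=\max_{1\le i\le d}\theta_i\sigma_i(S),\qquad d=m\ell+m,\quad\theta_i\ge0,$$
where $(\sigma_1,\dots,\sigma_d)$ is one of $2^{O(m\log^2m)}$ fixed lists. To see this, use one entry for each nonempty $E_u$, namely the maximum of its pieces divided by $u$. Use one entry $\mathbf 1[x\in S]$ for each item, and pad with zeros. Such a list is specified by at most $m\ell$ records of $O(\log m)$ bits each.

Associate with $\sigma$ the set $\{(S,y):\sigma(S)\le y\le\rho_m\sigma(S)\}$. Fix a list and $t$ pairs $(S,y)$. Which of the pairs belong to this set is determined by comparing each $\theta_i$ with at most $2t$ thresholds. The class therefore induces at most $2^{O(m\log^2m)}(4t+1)^d$ membership patterns on $t$ pairs. So its VC dimension is $D=O(m\log^2m)$.

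By Part 1, some set in this class contains every pair $(S,f(S))$. The learner outputs any $\sigma\in\mathcal C$ whose set contains all the samples. By the VC bound for consistent hypotheses [BEHW], $O(\varepsilon^{-1}(D\log(2/\varepsilon)+\log(1/\delta)))$ samples ensure that, with probability at least $1-\delta$, every such set has measure at least $1-\varepsilon$. ∎
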